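\documentclass[12pt]{amsart}
\usepackage{amssymb,mathtools,hyperref}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\E}{\mathbb E}
\newcommand{\Pp}{\mathbb P}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\one}{\mathbf 1}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\eps}{\varepsilon}
\newcommand{\sT}{\mathsf T}
\newcommand{\sR}{\mathsf R}
\newcommand{\cP}{\mathcal P}
\newcommand{\cE}{\mathcal E}

\begin{document}
\title[Greedy animals and last passage percolation]{Greedy lattice animals and last passage percolation: the criterion for linear growth and critical asymptotics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Place independent copies of a random variable $X\ge0$ on the sites of $\Z^d$, $d\ge2$. We prove that the largest weight of a lattice animal, of a self-avoiding path, or of a directed path of size $n$ grows linearly in $n$ if and only if
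\[
 \int_0^\infty\bigl(t^d\,\Pp(X>t)\bigr)^{2/(d+1)}\frac{\dd t}{t}<\infty .
\]
This closes the gap between the necessary and the sufficient conditions of Cox, Gandolfi, Griffin, and Kesten (1993) and Martin (2002). For every law and every $n$, we determine the expected optimal weights up to factors depending only on $d$. For the critical tail $\Pp(X>t)\sim t^{-d}$, we show that the last passage time to $nx$, divided by $n(\log n)^{(d+1)/(2d)}$, converges almost surely and in $L^1$ to a constant multiple of $(x_1\cdots x_d)^{1/d}$. The constant is characterized by a Poisson variational problem with quadratic cost. The proofs have parallels with the refinement and one-step comparison method that Ding, He, Liang, and Zheng (2026) used for random series--parallel graphs.
\end{abstract}
\maketitle

\section{Introduction}

An optimal path in a heavy-tailed medium is attracted both by rare large weights and by frequent small ones. Every detour uses up length, so weights of different magnitudes compete for one resource. The growth of the optimal weight depends on how the gains available at the different magnitudes combine.

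Greedy lattice animals and last passage percolation are the basic models for this competition. Let $d\ge2$, and let $(X_v)_{v\in\Z^d}$ be independent copies of a random variable $X$ with values in $[0,\infty)$. The weight of a set of sites is the sum of $X_v$ over the set. Let $N_n$ be the largest weight of a connected set of $n$ sites containing the origin, and $M_n$ the largest weight of a self-avoiding path of $n$ sites starting at the origin. A nearest-neighbor path is \emph{directed} if all its coordinates are nondecreasing. For $x\in(0,\infty)^d$, let $T(x)$ be the largest weight of a directed path in $\Z^d\cap\prod_i[0,x_i)$, and put $T_n=T(n\one)$, where $\one=(1,\dots,1)$. Then
\begin{equation}\label{eq:order}
 T_{\lceil n/d\rceil}\le M_n\le N_n .
\end{equation}

These quantities grow linearly for bounded weights and faster for sufficiently heavy tails. Two questions arise.
\begin{enumerate}
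\item Exactly which laws of $X$ give linear growth?
\item What are the growth rate and the limit shape for the critical tail $\Pp(X>t)\sim t^{-d}$?
\end{enumerate}

The first question goes back to Cox, Gandolfi, Griffin, and Kesten~\cite{CGGK}. They showed that $\E X^d<\infty$ is necessary for linear growth and that $\E X^d(\log^+X)^{d+\eps}<\infty$ is sufficient. Under the latter assumption, Gandolfi and Kesten~\cite{GK} proved that $N_n/n$ and $M_n/n$ converge almost surely and in $L^1$ to constants. Martin~\cite{Martin02,Martin04} weakened the sufficient condition to
\begin{equation}\label{eq:martin}
 \int_0^\infty\Pp(X>t)^{1/d}\dd t<\infty ,
\end{equation}
and raised the problem of closing the remaining gap; see also~\cite{Martin06}. Ganguly, Ginsburg, and Nam~\cite{GGN} then showed that the moment condition is not sufficient, by exhibiting planar examples with $\E X^2<\infty$ and superlinear $T_n$. To our knowledge, \eqref{eq:martin} has remained the best sufficient condition.

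As for the second question, Hambly and Martin~\cite{HM} found the planar scaling limit for tails of index $\alpha<2$. In the critical planar case $\alpha=2$, the multiscale construction of~\cite{GGN} gives a lower bound of order $n(\log n)^{3/4}/\log\log n$, while the upper bound given there has order $n\log n$.

This paper answers both questions in every dimension. The exact condition for linear growth lies strictly between the moment condition and \eqref{eq:martin}. At criticality, the planar exponent $3/4$ is the correct one, no iterated logarithm appears, and the normalized passage time has a deterministic limit.

\subsection{Main results}

Throughout the paper,
\[
 q=\frac{2d}{d+1},\qquad r=q-1=\frac{d-1}{d+1}.
\]
For a finite measure $\nu$ on $(0,\infty)$, set
\begin{equation}\label{eq:norm}
 \|\nu\|=\left(\int_0^\infty\bigl(t^d\,\nu((t,\infty))\bigr)^{2/(d+1)}\frac{\dd t}{t}\right)^{1/q}.
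\end{equation}
We write $\|X\|$ when $\nu$ is the law of $X$ restricted to $(0,\infty)$. Up to normalization, this is the quasi-norm of the Lorentz space $L^{d,q}$. The moment condition and \eqref{eq:martin} correspond to $L^{d,d}$ and $L^{d,1}$. In the first two theorems, $Z_n$ is any one of $N_n$, $M_n$, $T_n$, and $c,C\in(0,\infty)$ depend only on $d$.

\begin{theorem}[Criterion for linear growth]\label{thm:criterion}
For every law of $X$ there is a deterministic $v_Z\in[0,\infty]$ such that $Z_n/n\to v_Z$ almost surely, and
\[
 c\|X\|\le v_Z\le\E\sup_{n\ge1}\frac{Z_n}{n}\le C\|X\|.
\]
In particular, $v_Z<\infty$ if and only if $\|X\|<\infty$. In that case the convergence also holds in $L^1$.
\end{theorem}

\begin{theorem}[First moments at every scale]\label{thm:moments}
For every law of $X$ and every $n\ge1$,
\[
 c\Lambda_n\le\E Z_n\le C\Lambda_n,\qquad
 \Lambda_n:=\inf_{t\ge0}\bigl\{n\|X\wedge t\|+n^d\,\E(X-t)_+\bigr\}.
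\]
\end{theorem}

The critical constant comes from the following \emph{quadratic model}. Let $\nu$ be a finite measure on $(0,\infty)$ with bounded support. Take a Poisson process of points $(\tau,u)\in\R\times\R^{d-1}$ with marks $w$ and intensity $\dd\tau\dd u\,\nu(\mathrm dw)$. A \emph{path of duration $\rho$} is a possibly empty list $\gamma$ of Poisson points $(\tau_i,u_i)_{1\le i\le m}$ with $0<\tau_1<\dots<\tau_m<\rho$. Let $w(\gamma)$ be the sum of its marks. With $(\tau_0,u_0)=(0,0)$ and $(\tau_{m+1},u_{m+1})=(\rho,0)$, put
\[
 \cE(\gamma)=\sum_{i=0}^m\frac{|u_{i+1}-u_i|^2}{2(\tau_{i+1}-\tau_i)},\qquad
 \widehat g_\nu(\rho)=\E\sup_\gamma\{w(\gamma)-\cE(\gamma)\}.
\]
The function $\widehat g_\nu$ is nonnegative and superadditive, so
\[
 A(\nu):=\lim_{\rho\to\infty}\widehat g_\nu(\rho)/\rho
\]
exists. For $0<a<b\le\infty$, let $\nu_{a,b}$ be the measure with density $d\cdot w^{-d-1}$ on $[a,b)$.

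\begin{theorem}[Limit shape at the critical tail]\label{thm:critical}
The limit
\[
 \lambda_*=\lim_{L\to\infty}\frac{A(\nu_{1,L})}{\log L}
\]
exists in $(0,\infty)$. If $t^d\,\Pp(X>t)\to\beta\in(0,\infty)$ as $t\to\infty$, then for every $x\in(0,\infty)^d$,
\[
 \frac{T(nx)}{n(\log n)^{(d+1)/(2d)}}\longrightarrow
 \sqrt d\,(q\lambda_*)^{1/q}\,(\beta x_1\cdots x_d)^{1/d}
 \qquad\text{a.s.\ and in }L^1.
\]
\end{theorem}

\begin{remark}
In the plane, the criterion reads $\int_0^\infty t^{1/3}\Pp(X>t)^{2/3}\dd t<\infty$. For a comparison in any dimension, suppose that $\Pp(X>t)\asymp t^{-d}(\log t)^{-b}$ for large $t$, with $b\ge0$. The moment condition means $b>1$, and \eqref{eq:martin} means $b>d$. By Theorem~\ref{thm:criterion}, growth is linear exactly when $b>(d+1)/2$. By Theorem~\ref{thm:moments}, $\E Z_n/n$ has order $(\log n)^{(d+1-2b)/(2d)}$ below this threshold and $(\log\log n)^{(d+1)/(2d)}$ at it. We do not obtain a closed form for $\lambda_*$, and for $N_n$ and $M_n$ at the critical tail we determine only the order of the mean.
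\end{remark}

\subsection{Proof outline}

Ding, He, Liang, and Zheng~\cite{DHLZ} study growth rates on random series--parallel graphs with three tools. They refine a coarse optimizer by conditionally independent fine ones. They control the Jensen gap between a mean and a logarithmic exponential moment. They obtain sharp asymptotics by iterating one-step inequalities for upper and lower comparison profiles, which are suggested by a continuum limit. Our proofs have analogous steps, and for Theorem~\ref{thm:critical} we likewise compare with a continuum limit. The lattice has no recursive structure, so we take the \emph{magnitudes of the weights} as the generations.

We first pass to a Poisson environment. If a path is cut at its heaviest points, each piece solves the same problem with lighter weights. This gives a recursion over the dyadic levels of weight. Suppose that level $k$ has weight $2^k$ and density $p_k$. By itself it yields a weight of order $a_k=2^kp_k^{1/d}$ per unit length, and summing these yields leads to \eqref{eq:martin}.

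For the upper bound, we charge a price $K$ per unit length and compare exponential moments with the profile $\exp(-2^{-k}K|x|)$. One step of the recursion preserves this profile and lowers $K$ only by a fraction $C(a_k/K)^q$. Jensen's inequality carries the estimate to the next level. Hence any price with $K^q\ge C\sum_ka_k^q$ survives all the levels. For the lower bound, the profile is $K(x_1\cdots x_d)^{1/d}$, and conditional refinement raises $K^q$ by at least $ca_k^q$ at level $k$. The sum $\sum_ka_k^q$ is comparable to $\|X\|^q$.

For Theorem~\ref{thm:critical}, one step adds a whole block of weights whose endpoints have ratio $L$. When $K$ is large, this step is described by the quadratic model. The upper and lower comparisons then raise $K^q$ by the same amount $qd^{q/2}A(\nu_{1,L})$, up to errors that become negligible as $L\to\infty$.

\subsection{Further related work}

Poisson greedy paths were studied by Gou\'er\'e and Marchand~\cite{GM} under the analogue of \eqref{eq:martin}. The quadratic model is a marked form of the action problem for the Burgers equation with Poisson forcing, studied by Bakhtin, Cator, and Khanin~\cite{BCK}. First-moment bounds of the type in Lemma~\ref{lem:count} appear in the work of Berger and Torri~\cite{BT}. Collecting points from thin tubes, one scale after another, is the idea behind the lower bounds in~\cite{GGN}. Our Lemma~\ref{lem:tube} is a step of that kind.

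The exponent $3/4$ also occurs in minimax matching~\cite{LS} and for Gaussian lattice animals normalized by their perimeter~\cite{DW}. In the Gaussian setting, Otto, Palmieri, and Wagner~\cite{OPW} obtained a logarithmic growth constant for a problem with quadratic cost, and Cheng, Otto, and Palmieri~\cite{COP} studied the corresponding isoperimetric problem. Theorem~\ref{thm:critical} is a heavy-tailed counterpart of these results, and its proof does not use them.

\subsection{Organization and conventions}

Section~\ref{sec:prelim} sets up the Poisson model. Theorems~\ref{thm:criterion} and~\ref{thm:moments} are proved in Section~\ref{sec:criterion}, and Theorem~\ref{thm:critical} in Section~\ref{sec:critical}. Two approximation results needed there are proved in the appendices.

Constants $c,C\in(0,\infty)$ depend only on $d$ and may vary between occurrences. We write $|\cdot|$ for Euclidean length and $|\nu|$ for total mass. Inequalities between vectors are coordinatewise. The notation $Z_n[Y]$ or $T(x)[Y]$ means that the weights $(Y_v)$ replace $(X_v)$.

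Besides Kingman's theorem, we use four published results. The first is the law of large numbers of~\cite{GK} stated above, for bounded weights only. The second is the multivariate Mecke formula~\cite[Chapter~4]{LP}: the expected sum of a nonnegative function over $m$-tuples of distinct Poisson points is its integral against the $m$-th power of the intensity. The third is the Harris inequality~\cite[Chapter~20]{LP}: square-integrable increasing functions of a Poisson process are nonnegatively correlated. The fourth is the concentration inequality \eqref{eq:selfbound}.

\section{Preliminaries}\label{sec:prelim}

Here we put \eqref{eq:norm} in dyadic form, describe the recursion over weights, and bound the Jensen gap. All measures on $(0,\infty)$ are finite.

\subsection{Dyadic levels}

Given $\nu$, define for $k\in\Z$
\begin{equation}\label{eq:levels}
 p_k=\nu\bigl((2^{k-1},2^k]\bigr),\qquad a_k=2^kp_k^{1/d}.
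\end{equation}

\begin{lemma}\label{lem:dyadic}
We have $c\|\nu\|^q\le\sum_ka_k^q\le C\|\nu\|^q$. Also $\|\lambda\nu\|=\lambda^{1/d}\|\nu\|$ for $\lambda>0$.
\end{lemma}

\begin{proof}
Note that $2/(d+1)=q/d\le1$, which gives the scaling relation. By monotonicity of the tail, $\|\nu\|^q$ is comparable to $\sum_k2^{kq}(\sum_{j\ge k}p_j)^{q/d}$. This sum is at least $\sum_ka_k^q$. It is at most $\sum_jp_j^{q/d}\sum_{k\le j}2^{kq}\le C\sum_ja_j^q$.
\end{proof}

\subsection{The Poisson model and conditional refinement}

Let $\cP_\nu$ be a Poisson process of points $z\in\R^d$ with marks $w$ and intensity $\dd z\,\nu(\mathrm dw)$. For $x\ge0$, put $\Pi(x)=(x_1\cdots x_d)^{1/d}$. This function is concave and homogeneous of degree one, hence superadditive.

For $x\le y$, a \emph{chain} from $x$ to $y$ is a possibly empty list $\gamma$ of Poisson points with $x<z_1<\dots<z_m<y$. Put $z_0=x$ and $z_{m+1}=y$. Let $w(\gamma)$ be the sum of the marks, and define the deficit
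\[
 D(\gamma)=\Pi(y-x)-\sum_{i=0}^m\Pi(z_{i+1}-z_i)\ge0 .
\]
Removing a point from a chain does not increase its deficit. For $K\ge0$, set
\[
 G_{\nu,K}(x,y)=\max_\gamma\{w(\gamma)-KD(\gamma)\}\ge0,\qquad
 \sT_\nu=G_{\nu,0}.
\]
For $s\ge0$, we abbreviate $G_{\nu,K}(s)=G_{\nu,K}(0,s\one)$ and $g_{\nu,K}(s)=\E G_{\nu,K}(s)$.

Translations and positive diagonal maps of determinant one preserve the law of $\cP_\nu$, the order, and the deficit. Therefore
\begin{equation}\label{eq:invariance}
 G_{\nu,K}(x,y)\overset{\mathrm d}{=}G_{\nu,K}\bigl(\Pi(y-x)\bigr).
\end{equation}
Concatenating chains shows that $g_{\nu,K}$ is superadditive, and hence nondecreasing. We may thus define
\begin{equation}\label{eq:speed}
 \phi(\nu,K)=\lim_{s\to\infty}\frac{g_{\nu,K}(s)}s=\sup_{s>0}\frac{g_{\nu,K}(s)}s,
 \qquad S(\nu)=\phi(\nu,0).
\end{equation}
All these means are nondecreasing in $\nu$.

\begin{proposition}[Conditional refinement]\label{prop:refine}
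Realize $\cP_{\mu+\nu}$ as the union of independent processes $\cP_\mu$ and $\cP_\nu$. Then
\begin{equation}\label{eq:recursion}
 \sT_{\mu+\nu}(s)=\max_\gamma\Bigl\{w(\gamma)+\sum_{i=0}^m\sT_\mu(z_i,z_{i+1})\Bigr\},
\end{equation}
where $\gamma$ runs over the chains of $\cP_\nu$ from $0$ to $s\one$. Given $\cP_\nu$, for each $\gamma$ the terms of the sum are independent, with the laws of $\sT_\mu(\Pi(z_{i+1}-z_i))$.

Suppose moreover that $K,b\ge0$, $0<\eps<1$, that $\E\sT_\mu(s)\ge Ks-b$ for all $s\ge0$, and that $\nu$ is carried by $[b/\eps,\infty)$. Then, for all $s\ge0$,
\begin{equation}\label{eq:lowerstep}
 \E\sT_{\mu+\nu}(s)\ge Ks-b+(1-\eps)\,g_{\nu,K/(1-\eps)}(s).
\end{equation}
\end{proposition}

\begin{proof}
Cutting a chain at its points from $\cP_\nu$ gives \eqref{eq:recursion}. The open boxes between consecutive points are disjoint, so the second assertion follows from \eqref{eq:invariance}. Under the additional assumptions, the conditional mean of the expression in braces is at least
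\[
 w(\gamma)+K(s-D(\gamma))-(m+1)b\ge Ks-b+(1-\eps)w(\gamma)-KD(\gamma).
\]
Maximize over $\gamma$ and take expectations.
\end{proof}

\subsection{The Jensen gap}

For $\theta\ge0$, write $\nu^\theta(\mathrm dw)=e^{\theta w}\nu(\mathrm dw)$. The next lemma absorbs the Jensen gap into this change of intensity. It is a form of the standard domination of a Gibbs point process by a Poisson process; compare~\cite{GKu}.

\begin{lemma}\label{lem:jensen}
If $\nu$ has bounded support, then for all $\theta,K,s\ge0$,
\[
 \log\E e^{\theta G_{\nu,K}(s)}\le\theta\,g_{\nu^\theta,K}(s).
\]
\end{lemma}

\begin{proof}
View $G=G_{\nu,K}(s)$ as a function of the configuration in $(0,s)^d$, and let $\Sigma$ be the sum of all marks there. Adding a point of mark $w$ raises $G$ by an amount in $[0,w]$. Thus $G$ is increasing and $G-\Sigma$ is decreasing. The law of $\cP_{\nu^\theta}$ in this box has density proportional to $e^{\theta\Sigma}$ with respect to that of $\cP_\nu$. Denoting its expectation by $\E^\theta$, the Harris inequality gives
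\[
 \frac{\mathrm d}{\mathrm d\theta}\log\E e^{\theta G}
 =\frac{\E^\theta[G\,e^{\theta(G-\Sigma)}]}{\E^\theta[e^{\theta(G-\Sigma)}]}\le\E^\theta G .
\]
The last expression is nondecreasing in $\theta$, and integration finishes the proof.
\end{proof}

\section{Proof of Theorems~\ref{thm:criterion} and~\ref{thm:moments}}\label{sec:criterion}

Both theorems follow from two estimates for the Poisson model. We state them and deduce the theorems in Section~\ref{sec:transfer}, and prove them in Sections~\ref{sec:max} and~\ref{sec:low}.

\subsection{From the Poisson model to the lattice}\label{sec:transfer}

A \emph{loop} is a closed polygon $\gamma=(0,z_1,\dots,z_m,0)$, where $m\ge1$ and the $z_i$ are distinct points of $\cP_\nu$. Let $|\gamma|$ be its length and $w(\gamma)$ the sum of its marks. Put
\[
 \sR_\nu=\sup_\gamma w(\gamma)/|\gamma| ,
\]
with $\sR_\nu=0$ if there is no loop.

\begin{proposition}\label{prop:max}
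For every $\nu$, we have $\E\sR_\nu\le C\|\nu\|$.
\end{proposition}

A chain from $0$ to $s\one$ defines a loop of length at most $2ds$. Hence
\begin{equation}\label{eq:Tupper}
 \E\sT_\nu(s)\le Cs\|\nu\| .
\end{equation}

\begin{proposition}\label{prop:low}
If $\nu$ is carried by $(0,W]$, then $\E\sT_\nu(s)\ge cs\|\nu\|-W$ for all $s\ge0$.
\end{proposition}

Granting these propositions for now, we derive their lattice versions.

\begin{lemma}\label{lem:lattice}
For every law of $X$, all $n\ge1$, and all $W\ge0$,
\begin{equation}\label{eq:lattice}
 \E\sup_{m\ge1}\frac{Z_m}m\le C\|X\|,\qquad
 \E T_n\ge cn\|X\wedge W\|-W .
\end{equation}
\end{lemma}

\begin{proof}
Let $\nu$ be the law of $X$ restricted to $(0,\infty)$, and let $0<\eps\le1$. In each cell $v+[0,1)^d$, place an independent Poisson number $\pi_v$ of uniform points, with $\E\pi_v=\eps$. Mark them with independent copies $X_{v,1},X_{v,2},\dots$ of $X$, where $X_{v,1}=X_v$. The points with positive marks form a copy of $\cP_{\eps\nu}$.

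For the first bound, take $\eps=1$ and put $Y_v=X_v\one_{\{\pi_v\ge1\}}$. A connected set of $m$ sites is covered by a closed walk of length at most $2m$ around a spanning tree. If the set contains $0$, the first points of its cells with $Y_v>0$ therefore lie on a loop of length at most $(2+2\sqrt d)m$. Hence $\sup_mN_m[Y]/m\le C\sR_\nu$. Conditional Jensen, given $(X_v)$, yields
\[
 (1-e^{-1})\,\E\sup_m\frac{N_m}m\le\E\sup_m\frac{N_m[Y]}m\le C\|X\| .
\]
The bounds for $M_m$ and $T_m$ follow from \eqref{eq:order}.

For the second bound, we may assume $X\le W$. The cells met by a chain lie on one directed path, so
\[
 \sT_{\eps\nu}(n)\le T_n+\sum_{i\ge2}T_n\bigl[X_{\cdot,i}\one_{\{\pi_\cdot\ge i\}}\bigr].
\]
We have $\Pp(\pi_v\ge i)\le\eps^i/i!$. By the first bound and Lemma~\ref{lem:dyadic}, the sum has mean at most $C\eps^{2/d}n\|X\|$. By Proposition~\ref{prop:low}, the left side has mean at least $c\eps^{1/d}n\|X\|-W$. Now fix $\eps$ small in terms of $d$.
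\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:criterion}]
For $W<\infty$, the ratio $Z_n[X\wedge W]/n$ converges almost surely and in $L^1$ to a constant $v(W)$. This follows from~\cite{GK} for $N_n$ and $M_n$, and from Kingman's theorem for $T_n$. By \eqref{eq:lattice} and \eqref{eq:order}, $v(W)\ge c\|X\wedge W\|$. Set $v_Z=\sup_Wv(W)$. Then
\[
 \liminf_{n\to\infty}Z_n/n\ge v_Z\ge c\|X\|\qquad\text{a.s.},
\]
which settles the case $\|X\|=\infty$. If $\|X\|<\infty$, we use
\[
 \limsup_{n\to\infty}\frac{Z_n}n\le v_Z+\sup_{n\ge1}\frac{Z_n[(X-W)_+]}n .
\]
The last term has mean at most $C\|(X-W)_+\|$, which tends to zero as $W\to\infty$ by dominated convergence in \eqref{eq:norm}. Thus $Z_n/n\to v_Z$ almost surely. The first bound in \eqref{eq:lattice} supplies the upper estimate and an integrable dominating variable.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:moments}]
For every $t\ge0$,
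\[
 N_n\le N_n[X\wedge t]+\sum_{v\in\Z^d\cap(-n,n)^d}(X_v-t)_+ ,
\]
so $\E N_n\le C\Lambda_n$ by \eqref{eq:lattice}. Next, let $t_n=\inf\{t\ge0:\Pp(X>t)\le n^{-d}\}$. Since $T_n$ is at least the maximum of $n^d$ independent weights,
\[
 \E T_n\ge c\int_0^\infty\min\{1,n^d\Pp(X>t)\}\dd t
 =c\bigl(t_n+n^d\E(X-t_n)_+\bigr).
\]
Combining this with the second bound in \eqref{eq:lattice} at $W=t_n$ gives $\E T_n\ge c\Lambda_n$. Finally, $\Lambda_n$ is nondecreasing and $\Lambda_{dn}\le d^d\Lambda_n$, so \eqref{eq:order} gives both bounds for all three models.
\end{proof}

\subsection{The maximal inequality}\label{sec:max}

Write $\psi_\kappa(x)=e^{-\kappa|x|}$ for $x\in\R^d$. The exponent $q$ enters through the following comparison.

\begin{lemma}\label{lem:barrier}
There is $C_0=C_0(d)$ with the following property. If $z\ge0$ and $\delta:=(C_0z)^{2/(d+1)}\le1/2$, then
\begin{equation}\label{eq:barrier}
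 \psi_1+z\,\psi_1*(2\psi_{1-\delta})\le2\psi_{1-\delta}.
\end{equation}
Consequently, $\sum_{m\ge0}z^m\psi_1^{*(m+1)}\le2\psi_{1-\delta}$.
\end{lemma}

\begin{proof}
Assume $z>0$. Given $x$, choose a unit vector $\xi$ with $\langle x,\xi\rangle=|x|$. Then $|x-y|\ge|x|-\langle y,\xi\rangle$. Using polar coordinates and the inequality $1-(1-\delta)\cos\vartheta\ge\delta+\vartheta^2/\pi^2$ on $[0,\pi]$, we get
\begin{align*}
 \frac{\psi_1*\psi_{1-\delta}(x)}{\psi_{1-\delta}(x)}
 &\le\int_{\R^d}e^{-|y|+(1-\delta)\langle y,\xi\rangle}\dd y\\
 &\le C\int_0^\infty\frac{\vartheta^{d-2}\dd\vartheta}{(\delta+\vartheta^2/\pi^2)^d}
 =C_1\delta^{-(d+1)/2}.
\end{align*}
With $C_0=2C_1$, each term on the left of \eqref{eq:barrier} is at most $\psi_{1-\delta}$. The map $f\mapsto\psi_1+z\psi_1*f$ preserves pointwise order, and its iterates started from $0$ are the partial sums of the series. This proves the last assertion.
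\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:max}]
Assume $0<\|\nu\|<\infty$. Say that a point has \emph{level} $k$ if its mark lies in $(2^{k-1},2^k]$, and round that mark up to $2^k$. The levels form independent Poisson processes with the densities $p_k$ of \eqref{eq:levels}. By monotone convergence, it suffices to keep the levels $k_0\le k\le k_1$ and obtain a bound independent of $k_0,k_1$.

Let $K\ge C_2\|\nu\|$ and put
\[
 z_k=2e\,(2a_k/K)^d,\qquad\delta_k=(C_0z_k)^{2/(d+1)}=C(a_k/K)^q .
\]
By Lemma~\ref{lem:dyadic}, we can fix $C_2=C_2(d)$ so that $\sum_k\delta_k\le1/2$. Define $K_{k_0-1}=K$ and $K_k=(1-\delta_k)K_{k-1}$. Then $K_k\ge K/2$ for all $k$.

\medskip\noindent\emph{Step 1: Propagate an exponential profile.}
Let $\mathbf e=((x_i,y_i))_{i\le I}$ be a finite list of pairs of points of $\R^d$. Define
\[
 F_k(\mathbf e)=\sup\sum_{i\le I}\bigl(w(\gamma_i)-K|\gamma_i|\bigr).
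\]
Here $\gamma_i$ is a polygon from $x_i$ to $y_i$ whose intermediate vertices are Poisson points of level at most $k$. Only intermediate vertices count toward $w(\gamma_i)$, and no Poisson point may serve twice as an intermediate vertex in the family. We claim that, for every deterministic $\mathbf e$ and $k_0-1\le k\le k_1$,
\begin{equation}\label{eq:induction}
 \E\exp\bigl(2^{-k}F_k(\mathbf e)\bigr)\le\prod_{i\le I}4\exp\bigl(-2^{-k}K_k|y_i-x_i|\bigr).
\end{equation}
For $k=k_0-1$ there are no points, and the claim is clear. Suppose that it holds at $k-1$, and put $\kappa=2^{-k}K_{k-1}$. Jensen's inequality for the square root gives, for every list $\mathbf e'$,
\begin{equation}\label{eq:root}
 \E\exp\bigl(2^{-k}F_{k-1}(\mathbf e')\bigr)\le\prod_{(x,y)\in\mathbf e'}2\psi_\kappa(y-x).
\end{equation}
Cut each $\gamma_i$ at its vertices of level $k$. This shows that
\begin{equation}\label{eq:cut}
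 \exp\bigl(2^{-k}F_k(\mathbf e)\bigr)\le\sum e^{m_1+\dots+m_I}\exp\bigl(2^{-k}F_{k-1}(\mathbf e')\bigr).
\end{equation}
The sum runs over all ways of inserting an ordered list of $m_i\ge0$ points of level $k$ between $x_i$ and $y_i$, with all inserted points distinct, and $\mathbf e'$ is the resulting list of consecutive pairs.

Condition on level $k$, apply \eqref{eq:root}, and then use the Mecke formula. The mean of the right side of \eqref{eq:cut} is at most
\[
 \prod_{i\le I}2\sum_{m\ge0}(2ep_k)^m\psi_\kappa^{*(m+1)}(y_i-x_i).
\]
Now $\psi_\kappa^{*(m+1)}(x)=\kappa^{-dm}\psi_1^{*(m+1)}(\kappa x)$ and $2ep_k\kappa^{-d}=2e(a_k/K_{k-1})^d\le z_k$. By Lemma~\ref{lem:barrier}, the $i$-th factor is at most $4\psi_{(1-\delta_k)\kappa}(y_i-x_i)$. This proves \eqref{eq:induction}.

\medskip\noindent\emph{Step 2: Sum over the highest level of a loop.}
If $\sR_\nu>K$, some loop satisfies $w(\gamma)>K|\gamma|$. Let $k$ be the highest level on it. Then, for the single pair $\mathbf e=((0,0))$, the terms with $m_1\ge1$ in \eqref{eq:cut} add up to at least one. By the computation in Step~1, their sum has mean at most
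\[
 2\sum_{m\ge1}z_k^m\psi_1^{*(m+1)}(0)\le4z_k\,\psi_1*\psi_{1-\delta_k}(0)\le Cz_k .
\]
Since $q\le d$, Markov's inequality and Lemma~\ref{lem:dyadic} give
\[
 \Pp(\sR_\nu>K)\le CK^{-d}\sum_ka_k^d\le C\bigl(\|\nu\|/K\bigr)^d
 \qquad\text{for }K\ge C_2\|\nu\| .
\]
Integrating in $K$ proves the proposition, because $d\ge2$.
\end{proof}

\subsection{The matching lower bound}\label{sec:low}

Write $x=t\one+y$ with $y\perp\one$. If $x\ge0$ and $t>0$, then
\begin{equation}\label{eq:amgm}
 c\frac{|y|^2}t\le t-\Pi(x)\le C\frac{|y|^2}t,\qquad
 t-\Pi(x)=\frac{|y|^2}{2d\,t}\Bigl(1+O\Bigl(\frac{|y|}t\Bigr)\Bigr).
\end{equation}
Indeed, by homogeneity we may take $t=1$. Near $y=0$ this is Taylor's formula. On the rest of the compact simplex, it follows from the strict inequality between the arithmetic and geometric means.

\begin{lemma}\label{lem:tube}
Let $\nu$ have mass $p>0$ at a single point $w$, and put $a=wp^{1/d}$. For all $K,s\ge0$,
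\[
 g_{\nu,K}(s)\ge c\,a^q(a+K)^{-r}s-w .
\]
\end{lemma}

\begin{proof}
For a small constant $c_1\le1/6$, put
\[
 \eta=c_1\Bigl(\frac a{a+K}\Bigr)^{d/(d+1)},\qquad \ell=p^{-1/d}\eta^{-(d-1)/d}.
\]
The tube $\{t\one+y:\ell/3\le t\le2\ell/3,\ y\perp\one,\ |y|\le\eta\ell\}$ lies in $(0,\ell)^d$ and has volume $c\ell^d\eta^{d-1}=c/p$. It therefore contains a Poisson point with probability at least $c$. By \eqref{eq:amgm}, the chain from $0$ to $\ell\one$ consisting of such a point satisfies
\[
 KD(\gamma)\le CK\eta^2\ell=Cc_1^{(d+1)/d}\frac{K}{a+K}\,w\le\frac w2
\]
once $c_1$ is small. Thus $g_{\nu,K}(\ell)\ge c_2w$ for some $c_2=c_2(d)\in(0,1]$. By superadditivity, $g_{\nu,K}(s)\ge c_2w(s/\ell-1)$. It remains to note that $w/\ell=a\eta^{(d-1)/d}=ca^q(a+K)^{-r}$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:low}]
Round the marks of level $k$ down to $2^{k-1}$. Fix $k_0$, and let $\mu_k$ be the rounded measure restricted to the levels $k_0,\dots,k$. We construct $K_k\ge0$ such that
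\begin{equation}\label{eq:lowind}
 \E\sT_{\mu_k}(s)\ge K_ks-2^{k-1}\quad(s\ge0),\qquad K_k^q\ge c\sum_{j=k_0}^ka_j^q .
\end{equation}
Start from $K_{k_0-1}=0$. If $a_k=0$, take $K_k=K_{k-1}$. Otherwise, add level $k$ by \eqref{eq:lowerstep} with $b=2^{k-2}$ and $\eps=1/2$. Lemma~\ref{lem:tube} then gives the first part of \eqref{eq:lowind} with
\[
 K_k=K_{k-1}+\Delta,\qquad\Delta=ca_k^q(a_k+K_{k-1})^{-r}.
\]
If $K_{k-1}\ge a_k$, then $K_k^q-K_{k-1}^q\ge qK_{k-1}^r\Delta\ge ca_k^q$. If $K_{k-1}<a_k$, then $K_k^q-K_{k-1}^q\ge\Delta^q\ge ca_k^q$. This proves \eqref{eq:lowind}. Apply it at the largest $k$ with $2^{k-1}<W$, let $k_0\to-\infty$, and use Lemma~\ref{lem:dyadic}.
\end{proof}

\section{Proof of Theorem~\ref{thm:critical}}\label{sec:critical}

We first find the asymptotics of the mean of $\sT_*:=\sT_{\nu_{1,\infty}}$, and return to the lattice at the end. Put $A_L=A(\nu_{1,L})$. Let $\underline\lambda$ and $\overline\lambda$ be the lower and upper limits, as $s\to\infty$, of
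\[
 \frac{(\E\sT_*(s)/s)^q}{q\,d^{q/2}\log s}.
\]
For $s>1$, the marks of size at least $s$ in $(0,s)^d$ have expected sum $sd/(d-1)\le2s$. Hence
\begin{equation}\label{eq:bigmarks}
 \E\sT_{\nu_{1,s}}(s)\le\E\sT_*(s)\le\bigl(S(\nu_{1,s})+2\bigr)s .
\end{equation}
Since $\|\nu_{1,s}\|^q\asymp\log s$ for large $s$, Proposition~\ref{prop:low} and \eqref{eq:Tupper} give $0<\underline\lambda\le\overline\lambda<\infty$. Our goal is to show that
\begin{equation}\label{eq:sandwich}
 \overline\lambda\le\liminf_{L\to\infty}\frac{A_L}{\log L},
 \qquad
 \underline\lambda\ge\limsup_{L\to\infty}\frac{A_L}{\log L}.
\end{equation}

\subsection{Preliminaries}

The critical intensity is invariant under a simultaneous dilation of positions and marks. Thus, for $a,h>0$,
\begin{equation}\label{eq:scale}
 g_{h\nu_{a,aL},K}(s)=a\,g_{h\nu_{1,L},K}(s/a).
\end{equation}
In the quadratic model, the maps $(\tau,u)\mapsto(a\tau,\sqrt a\,u)$ preserve $\cE$. Thus
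\begin{equation}\label{eq:parabolic}
 \widehat g_{h\nu}(\rho)=\widehat g_\nu(h^{q/d}\rho),\qquad A(h\nu)=h^{q/d}A(\nu).
\end{equation}

To relate the two models, let $K>0$ and set
\[
 \omega_K=d^{-q/2}K^r .
\]
Identify $\one^\perp$ isometrically with $\R^{d-1}$, and introduce coordinates $(\tau,u)$ on $\R^d$ by
\begin{equation}\label{eq:coords}
 x=\omega_K\tau\one+(d\,\omega_K/K)^{1/2}u .
\end{equation}
The Jacobian is $d^{d/2}\omega_K^{(d+1)/2}K^{-(d-1)/2}=1$. In these coordinates, $\cP_\nu$ is therefore the Poisson process of the quadratic model. For $\tau>0$, define the cost of a step by
\[
 c_K(\tau,u)=K\bigl(\omega_K\tau-\Pi(x)\bigr)\ \text{ if }x\ge0,\qquad c_K(\tau,u)=\infty\ \text{ otherwise}.
\]
This cost is subadditive and homogeneous of degree one. By \eqref{eq:amgm},
\begin{equation}\label{eq:cost}
 c_K(\tau,u)\ge c_0\frac{|u|^2}{2\tau},\qquad
 c_K(\tau,u)\longrightarrow\frac{|u|^2}{2\tau}\quad(K\to\infty),
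\end{equation}
where $c_0=c_0(d)\in(0,1]$ and the convergence is locally uniform on $\{\tau>0\}$. The total cost of the steps of a chain from $x$ to $y$ equals $KD(\gamma)$ plus the cost of the single step $y-x$. In particular, $KD(\gamma)\ge c_0\cE(\gamma)$ for a chain from $0$ to $s\one$, regarded as a path of duration $s/\omega_K$.

\begin{lemma}\label{lem:count}
Let $m(\gamma)$ be the number of points of $\gamma$. For $z,\kappa,\rho>0$, the sum over paths of duration $\rho$ satisfies
\[
 \E\sum_\gamma z^{m(\gamma)}e^{-\kappa\cE(\gamma)}\le2\exp\bigl(C\rho\,(z|\nu|)^{q/d}\kappa^{-r}\bigr).
\]
\end{lemma}

\begin{proof}
Assume $\nu\ne0$, and let $\sigma>0$. Apply the Mecke formula, drop the cost of the last step, and insert the factor $e^{\sigma(\rho-\tau_m)}\ge1$. The mean is then at most $e^{\sigma\rho}\sum_{m\ge0}J^m$, where
\[
 J=z|\nu|\int_0^\infty\!\!\int_{\R^{d-1}}e^{-\kappa|u|^2/(2\tau)-\sigma\tau}\dd u\dd\tau
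 =Cz|\nu|\kappa^{-(d-1)/2}\sigma^{-(d+1)/2}.
\]
Choose $\sigma$ so that $J=1/2$.
\end{proof}

The next two results are proved in Appendices~\ref{app:quadratic} and~\ref{app:lattice}, respectively. In the first, it matters that $B_\eps$ does not depend on $\nu$.

\begin{proposition}\label{prop:quadratic}
For each $\eps\in(0,1)$ there is $B_\eps\in(0,\infty)$, depending only on $d$ and $\eps$, with the following property. If $\nu\ne0$ is carried by $(0,W]$, then $0<A(\nu)<\infty$, and for all $K\ge K_0(\nu,W,\eps)$ and all $s\ge0$,
\[
 (1-\eps)A(\nu)\frac s{\omega_K}-B_\eps W\le g_{\nu,K}(s)\le(1+\eps)A(\nu)\frac s{\omega_K}.
\]
\end{proposition}

\begin{proposition}\label{prop:ties}
There are i.i.d.\ weights $\widehat X_v\ge0$ with $t^d\,\Pp(\widehat X_v>t)\to1$ such that, for all $x\in\{1,2,\dots\}^d$,
\[
 \bigl|\E T(x)[\widehat X]-\E\sT_*(\Pi(x))\bigr|\le C\max_ix_i .
\]
\end{proposition}

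\subsection{Upper bound}

We need the following counterpart of \eqref{eq:lowerstep}.

\begin{lemma}\label{lem:upperstep}
Let $\mu$ and $\nu$ have bounded support. Let $\theta,K>0$ and $0<\eps<1$, and suppose that $K\ge S(\mu^\theta)$. Then
\[
 S(\mu+\nu)\le K+\phi\bigl(\nu,(1-\eps)K\bigr)+C\eps^{-r}\theta^{-q}|\nu|^{q/d}\,\omega_K^{-1}.
\]
\end{lemma}

Before proving it, we deduce the first inequality in \eqref{eq:sandwich}. Fix $L\ge2$ and $0<\eps\le1/2$. For $j\ge1$, put
\[
 \theta_j=\eps L^{-j},\qquad\mu_j=(\nu_{1,L^j})^{2\theta_j},\qquad K_j=S(\mu_j).
\]
Each $K_j$ is finite by \eqref{eq:Tupper}, and $K_j\to\infty$ by Proposition~\ref{prop:low}. We have $\mu_{j+1}\le\mu+\nu$, where
\[
 \mu=(\nu_{1,L^j})^{2\theta_{j+1}},\qquad\nu=e^{2\eps}\nu_{L^j,L^{j+1}}.
\]
Since $2\theta_{j+1}\le\theta_j$, we also have $\mu^{\theta_j}\le\mu_j$. Lemma~\ref{lem:upperstep} therefore applies with $\theta=\theta_j$ and $K=K_j$. As $|\nu|\le eL^{-jd}$, its last term is at most $C\eps^{-3}/\omega_{K_j}$. By \eqref{eq:scale}, Proposition~\ref{prop:quadratic} for the fixed measure $e^{2\eps}\nu_{1,L}$, and \eqref{eq:parabolic}, its middle term is at most $e^{5\eps}A_L/\omega_{K_j}$ for large $j$. Thus, for large $j$,
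\[
 K_{j+1}\le K_j+d^{q/2}\bigl(e^{5\eps}A_L+C\eps^{-3}\bigr)K_j^{-r}.
\]
Raise this to the power $q=1+r$ and use $K_j\to\infty$. It follows that
\[
 \limsup_{j\to\infty}K_j^q/j\le qd^{q/2}\bigl(e^{5\eps}A_L+C\eps^{-3}\bigr).
\]
For $j=\lceil\log s/\log L\rceil$ we have $S(\nu_{1,s})\le K_j$. Hence \eqref{eq:bigmarks} gives
\[
 \overline\lambda\le\frac{e^{5\eps}A_L+C\eps^{-3}}{\log L}.
\]
Taking the lower limit as $L\to\infty$ and then letting $\eps\downarrow0$ proves the first inequality in \eqref{eq:sandwich}.

\begin{proof}[Proof of Lemma~\ref{lem:upperstep}]
By Lemma~\ref{lem:jensen} and \eqref{eq:speed}, $\E e^{\theta\sT_\mu(s)}\le e^{\theta Ks}$ for all $s\ge0$. Replace the maximum in \eqref{eq:recursion} by a sum and use conditional independence. This gives
\begin{align*}
 \E\bigl[e^{\theta\sT_{\mu+\nu}(s)}\bigm|\cP_\nu\bigr]
 &\le\sum_\gamma e^{\theta(w(\gamma)+Ks-KD(\gamma))}\\
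 &\le e^{\theta Ks+\theta G_{\nu,(1-\eps)K}(s)}\sum_\gamma e^{-\eps\theta KD(\gamma)} .
\end{align*}
Take logarithms and apply Jensen's inequality, first conditionally and then to the last sum:
\[
 \E\sT_{\mu+\nu}(s)\le Ks+g_{\nu,(1-\eps)K}(s)+\frac1\theta\log\E\sum_\gamma e^{-\eps\theta KD(\gamma)} .
\]
Since $KD\ge c_0\cE$, we may bound the last expectation by Lemma~\ref{lem:count} with $z=1$, $\kappa=c_0\eps\theta$, and $\rho=s/\omega_K$. Divide by $s$ and let $s\to\infty$.
\end{proof}

\subsection{Lower bound}

Fix $L\ge2$ and $0<\eps\le1/2$, and put $Q=L(B_\eps+1)/\eps$. We construct a new increasing sequence $(K_j)_{j\ge j_0}$ such that
\begin{equation}\label{eq:lowprofile}
 \E\sT_{\nu_{1,Q^j}}(s)\ge K_js-\eps Q^j\qquad\text{for all }s\ge0 .
\end{equation}

\medskip\noindent\emph{Step 1: The initial profile.}
Proposition~\ref{prop:low}, applied to $\nu_{1,\eps Q^{j_0}}$, gives \eqref{eq:lowprofile} at $j_0$ with $K_{j_0}=c\|\nu_{1,\eps Q^{j_0}}\|$. Choose $j_0$ so large that $K_{j_0}\ge K_0(\nu_{1,L},L,\eps)$.

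\medskip\noindent\emph{Step 2: The one-step inequality.}
Assume \eqref{eq:lowprofile} at $j$, and add the block $\nu_{Q^j,LQ^j}$, noting that $LQ^j\le Q^{j+1}$. By \eqref{eq:lowerstep} with $b=\eps Q^j$, then \eqref{eq:scale} and Proposition~\ref{prop:quadratic},
\begin{align*}
 \E\sT_{\nu_{1,Q^{j+1}}}(s)
 &\ge K_js-\eps Q^j+(1-\eps)Q^jg_{\nu_{1,L},K_j/(1-\eps)}(sQ^{-j})\\
 &\ge\Bigl(K_j+(1-\eps)^3\frac{A_L}{\omega_{K_j}}\Bigr)s-(\eps+B_\eps L)Q^j .
\end{align*}
Since $\eps+B_\eps L\le\eps Q$, this is \eqref{eq:lowprofile} at $j+1$, with $K_{j+1}$ equal to the coefficient of $s$. By convexity,
\[
 K_{j+1}^q\ge K_j^q+qd^{q/2}(1-\eps)^3A_L .
\]

For $j=\lfloor\log s/\log Q\rfloor\ge j_0$, \eqref{eq:lowprofile} gives $\E\sT_*(s)\ge(K_j-\eps)s$. Therefore
\[
 \underline\lambda\ge\frac{(1-\eps)^3A_L}{\log L+\log((B_\eps+1)/\eps)} .
\]
Taking the upper limit as $L\to\infty$ and then letting $\eps\downarrow0$ proves the second inequality in \eqref{eq:sandwich}.

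\begin{proof}[Proof of Theorem~\ref{thm:critical}]
By \eqref{eq:sandwich}, $\lambda_*$ exists and equals $\underline\lambda=\overline\lambda\in(0,\infty)$. Thus
\begin{equation}\label{eq:poissonmean}
 \E\sT_*(s)\sim\sqrt d\,(q\lambda_*)^{1/q}\,s(\log s)^{1/q}.
\end{equation}
Dividing $X$ by $\beta^{1/d}$, we may assume $\beta=1$. Then $X$ and the weights $\widehat X_v$ of Proposition~\ref{prop:ties} have asymptotically equal upper quantiles. Under the quantile coupling, for every $\eps>0$ there is a constant $b_\eps$ with $|X_v-\widehat X_v|\le\eps\widehat X_v+b_\eps$. The paths defining $T(nx)$ have $O(n)$ sites. Writing $h_n=n(\log n)^{1/q}$, we obtain from Proposition~\ref{prop:ties} and \eqref{eq:poissonmean} that
\begin{equation}\label{eq:latticemean}
 \E T(nx)/h_n\longrightarrow\sqrt d\,(q\lambda_*)^{1/q}\,\Pi(x).
\end{equation}

Since $q<d$, we can choose $\alpha$ with $1/d<\alpha<1/q$. Put $W_n=n(\log n)^\alpha$ and $Y=T(nx)[X\wedge W_n]/W_n$. The tail assumption gives
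\[
 \Pp\bigl(T(nx)\ne W_nY\bigr)=O\bigl((\log n)^{-\alpha d}\bigr),\qquad
 \E T(nx)-W_n\E Y=O(n).
\]
Let $Y^{(v)}$ be the value of $Y$ when the weight at $v$ is set to zero. Considering an optimal path shows that $0\le Y-Y^{(v)}\le1$ and $\sum_v(Y-Y^{(v)})\le Y$. A nonnegative function of independent variables with these two properties is called self-bounding, and it satisfies~\cite[Theorem~6.12]{BLM}
\begin{equation}\label{eq:selfbound}
 \Pp(|Y-\E Y|\ge t)\le2\exp\Bigl(-\frac{t^2}{2\E Y+2t/3}\Bigr),\qquad t>0 .
\end{equation}
Here $\E Y\asymp(\log n)^{1/q-\alpha}$. Hence, for every $\eps>0$,
\[
 \Pp\bigl(|T(nx)-\E T(nx)|>\eps h_n\bigr)=O\bigl((\log n)^{-\alpha d}\bigr).
\]
Since $\alpha d>1$, this is summable along $n=\lceil a^k\rceil$ for every $a>1$. The Borel--Cantelli lemma gives almost-sure convergence along these sequences. As $T(nx)$ is nondecreasing in $n$, letting $a\downarrow1$ gives it along all $n$. Convergence in $L^1$ follows from \eqref{eq:latticemean} and Scheff\'e's lemma.
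\end{proof}

\begin{remark}[Origin of the exponent $q$]
Suppose that length costs $K$, and consider points of weight $w$ and density $p$. A detour of width $h$ spread over a length $\ell$ costs about $Kh^2/\ell$, and it reaches a point when $p\ell h^{d-1}\approx1$. Equating the cost with $w$ gives a gain $w/\ell\approx a^qK^{-r}$ per unit length, where $a=wp^{1/d}$. For directed paths, the lighter weights themselves set the price $K$. Each level therefore adds about $a^q$ to $K^{1+r}=K^q$.
\end{remark}

\appendix

\section{The quadratic limit}\label{app:quadratic}

This appendix proves Proposition~\ref{prop:quadratic}. Fix $\nu\ne0$ carried by $(0,W]$. We first treat a fixed duration, and then control the passage to long durations.

\begin{lemma}\label{lem:box}
We have $0<A(\nu)<\infty$. For every $\rho>0$, $g_{\nu,K}(\rho\omega_K)\to\widehat g_\nu(\rho)$ as $K\to\infty$.
\end{lemma}

\begin{proof}
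Let $U=\sum_\gamma\exp\bigl((w(\gamma)-c_0\cE(\gamma))/W\bigr)$, summed over paths of duration $\rho$. Lemma~\ref{lem:count} with $z=e$ shows that $\E U$ is finite and grows at most exponentially in $\rho$. Since $\widehat g_\nu(\rho)\le W\log\E U$, we get $A(\nu)<\infty$. With positive probability, a single point close to the axis has $w(\gamma)>\cE(\gamma)$, so $A(\nu)\ge\widehat g_\nu(1)>0$.

Use the coordinates \eqref{eq:coords} to realize all the variables $G_{\nu,K}(\rho\omega_K)$ on one Poisson process. Each is the maximum over paths of weight minus total $c_K$-cost. By \eqref{eq:cost}, only paths with $w(\gamma)\ge c_0\cE(\gamma)$ matter, for every $K$ and in the limit. There are finitely many of them, because $U<\infty$ almost surely. The cost of each converges to $\cE(\gamma)$, so the maxima converge almost surely. They are dominated by the integrable variable $W\log U$.
\end{proof}

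The next lemma uses a skeleton argument of the kind familiar from rates of convergence in first passage percolation~\cite{Alexander}.

\begin{lemma}\label{lem:skeleton}
For $0<\eps<1$ there is $B'_\eps\in(0,\infty)$, depending only on $d$ and $\eps$, such that for every $\rho>0$,
\[
 \rho\limsup_{K\to\infty}\omega_K\phi(\nu,K)\le\widehat g_\nu(e^{3\eps}\rho)+B'_\eps W .
\]
\end{lemma}

\begin{proof}
Work in the coordinates \eqref{eq:coords}. Put $\theta=\eps/W$ and $h=\sqrt{\eps\rho W}$. By \eqref{eq:cost}, for all large $K$,
\begin{equation}\label{eq:connector}
 c_K(\eps\rho,u)\le d\cdot W\qquad\text{whenever }|u|\le\sqrt d\,h .
\end{equation}
For $j\ge0$ and $v,v'\in h\Z^{d-1}$, let $H_j(v,v')$ be the maximum of weight minus total $c_K$-cost over polygons from $((j-\eps)\rho,v)$ to $((j+1+\eps)\rho,v')$ whose intermediate vertices are Poisson points with increasing times in $(j\rho,(j+1)\rho)$. These families are independent for different $j$.

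If the single step between the two endpoints has infinite cost, then $H_j(v,v')=-\infty$. Otherwise $H_j(v,v')$ is at most the value of $G_{\nu,K}$ between the endpoints minus the cost of that step. In the original coordinates, the value of $\Pi$ on that step is at most $(1+2\eps)\rho\omega_K$. Also $\nu^\theta\le e^\eps\nu$. By \eqref{eq:invariance}, Lemma~\ref{lem:jensen}, and \eqref{eq:cost},
\[
 \E e^{\theta H_j(v,v')}\le\exp\bigl(\theta\overline g-c\theta|v'-v|^2/\rho\bigr),
 \qquad\overline g:=g_{e^\eps\nu,K}\bigl((1+2\eps)\rho\omega_K\bigr).
\]
The sum of the right side over $v'$ equals $\Theta_\eps e^{\theta\overline g}$, where $\Theta_\eps=\sum_{k\in\Z^{d-1}}e^{-c\eps^2|k|^2}$.

Now take an optimal polygon for $G_{\nu,K}(n\rho\omega_K)$. Let $v_j$ be a point of $h\Z^{d-1}$ nearest to its position at time $j\rho$, so that $v_0=0$. Cut the polygon at the times $j\rho$. By homogeneity, this leaves the total cost unchanged. Extend the $j$-th piece by one segment at each end, to $((j-\eps)\rho,v_j)$ and to $((j+1+\eps)\rho,v_{j+1})$. By \eqref{eq:connector}, this adds at most $2d\cdot W$ to its cost. By subadditivity, we may then erase the two cutting vertices without raising the cost. Hence
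\[
 G_{\nu,K}(n\rho\omega_K)\le\sum_{j=0}^{n-1}\bigl(H_j(v_j,v_{j+1})+2d\cdot W\bigr).
\]
Summing over $v_1,\dots,v_n$ and using independence gives
\[
 \E e^{\theta G_{\nu,K}(n\rho\omega_K)}\le\bigl(\Theta_\eps e^{\theta\overline g+2d\eps}\bigr)^n .
\]
Apply Jensen's inequality and let $n\to\infty$. We obtain
\[
 \rho\omega_K\phi(\nu,K)\le\overline g+B'_\eps W,\qquad B'_\eps=2d+\eps^{-1}\log\Theta_\eps .
\]
By Lemma~\ref{lem:box}, $\overline g\to\widehat g_{e^\eps\nu}((1+2\eps)\rho)$ as $K\to\infty$. This limit is at most $\widehat g_\nu(e^{3\eps}\rho)$ by \eqref{eq:parabolic}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:quadratic}]
Write $A=A(\nu)$. Divide the inequality in Lemma~\ref{lem:skeleton} by $\rho$, and let $\rho\to\infty$ and then $\eps\downarrow0$. This gives $\limsup_K\omega_K\phi(\nu,K)\le A$. Conversely, \eqref{eq:speed} and Lemma~\ref{lem:box} give $\liminf_K\omega_K\phi(\nu,K)\ge\widehat g_\nu(\rho)/\rho$ for every $\rho$. Thus $\omega_K\phi(\nu,K)\to A$, and the upper bound follows from \eqref{eq:speed}.

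For the lower bound, let $\eps<1/5$. Lemma~\ref{lem:skeleton} now says that $\widehat g_\nu(\rho)\ge e^{-3\eps}A\rho-B'_\eps W$ for every $\rho$. Choose $\rho$ so that $A\rho=B'_\eps W/\eps$. Then $\widehat g_\nu(\rho)\ge(1-4\eps)A\rho$, so Lemma~\ref{lem:box} gives $g_{\nu,K}(\rho\omega_K)\ge(1-5\eps)A\rho$ for large $K$. By superadditivity, for all $s\ge0$,
\[
 g_{\nu,K}(s)\ge\Bigl(\frac s{\rho\omega_K}-1\Bigr)(1-5\eps)A\rho
 \ge(1-5\eps)A\frac s{\omega_K}-\frac{B'_\eps}\eps W .
\]
Replacing $\eps$ by $\eps/5$ completes the proof.
\end{proof}

\section{Proof of Proposition~\ref{prop:ties}}\label{app:lattice}

The lattice and Poisson models differ only through points whose cells share a coordinate. We show that such points carry at most a linear amount of weight.

Let $n=\max_ix_i$, and let $t_0=t_0(d)>1$ be a large constant. By \eqref{eq:Tupper}, discarding the marks below $t_0$ changes $\E\sT_*(\Pi(x))$ by at most $Cn$. We may therefore work with $\nu=\nu_{t_0,\infty}$. Let $\widehat X_v$ be the largest mark in the cell $v+[0,1)^d$, or zero if the cell is empty. Let $Y_v$ be the sum of the marks in the cell. For $t\ge t_0$, we have $\Pp(\widehat X_v>t)=1-\exp(-t^{-d})\sim t^{-d}$.

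Call a set of Poisson points in $\prod_i[0,x_i)$ \emph{strict} if its points can be ordered so that their cells increase strictly in every coordinate. Let $\underline T$ be the largest weight of a strict set. Both $T(x)[\widehat X]$ and $\sT_\nu(0,x)$ lie between $\underline T$ and $T(x)[Y]$ almost surely. By \eqref{eq:invariance}, it suffices to prove that
\begin{equation}\label{eq:tiegoal}
 \E\bigl(T(x)[Y]-\underline T\bigr)\le Cn .
\end{equation}

Consider all Poisson points in the cells of an optimal path for $T(x)[Y]$. For each $i\le d$, group them by the $i$-th coordinate of their cell, and flag all but one heaviest point in each group. The points that are never flagged form a strict set. If a group has $k(t)$ marks exceeding $t$, the weight flagged in it is
\[
 \int_0^\infty(k(t)-1)_+\dd t\le2\int_0^\infty\lfloor k(t)/2\rfloor\dd t .
\]
Let $J_i(t)$ be the largest $m\ge0$ for which the box contains $2m$ distinct points with marks exceeding $t$ and weakly increasing cells, such that the cells of the $(2l-1)$-th and $2l$-th points have the same $i$-th coordinate for every $l\le m$. Pairing consecutive points within each group shows that
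\begin{equation}\label{eq:tiesum}
 T(x)[Y]-\underline T\le2\sum_{i=1}^d\int_0^\infty J_i(t)\dd t .
\end{equation}

The points with marks exceeding $t$ have density $p=(t\vee t_0)^{-d}$. Count the weakly increasing sequences in each coordinate and apply the Mecke formula. For $m\ge1$, this gives
\[
 \Pp(J_i(t)\ge m)\le p^{2m}\binom{n+2m}{2m}^{d-1}\binom{n+m}m
 \le\Bigl(\sigma+\frac{\sigma n}m\Bigr)^{(2d-1)m},
\]
where $\sigma=e\,p^{2/(2d-1)}$. Choose $t_0$ so that $\sigma\le1/4$ for all $t$. If $\sigma n\ge1/4$, the bound is at most $2^{-m}$ for $m\ge4\sigma n$, so $\E J_i(t)\le4\sigma n+1\le8\sigma n$. If $\sigma n<1/4$, it is at most $(2\sigma n)^m$, so $\E J_i(t)\le4\sigma n$. In both cases,
\[
 \E J_i(t)\le Cn\,(t\vee t_0)^{-2d/(2d-1)} .
\]
This is integrable in $t$, so \eqref{eq:tiesum} implies \eqref{eq:tiegoal}. \qed

\end{document}
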